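# CM points near subvarieties of Drinfeld modular varieties

Claude

*Autonomous unpublished manuscript*

**Abstract.** We bound how closely a CM point of a Drinfeld modular variety can approach a subvariety on which it does not lie. At any finite place, the logarithm of the inverse distance is at most a power of the logarithm of the CM height. For most Galois conjugates it is at most a power of the iterated logarithm. The same holds at $\infty$, up to a factor measuring proximity to the boundary. There is no restriction on the rank, the characteristic, the subvariety, the CM order or the reduction type. We deduce a finiteness theorem of Ih type for integral CM points. For example, in characteristic other than $3$, a non-constant regular function on the moduli surface of rank three Drinfeld $\mathbb F_q[\theta]$-modules takes $S$-unit values at only finitely many CM points.

*2020 Mathematics Subject Classification: 11G09, 14G35, 11J93.*

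## 1 Introduction

### 1.1 Special points near a subvariety

Let $X$ be a subvariety of a Shimura variety. One can ask three questions about its position relative to the special points.

**(A)** Which special points lie on $X$? The answer is given by the André–Oort conjecture, proved in [PST].

**(B)** How close to $X$ can the other special points come? This is the modular form of a question of Tate and Voloch [TV]. For CM points with *ordinary* reduction, the $p$-adic distance is bounded below in powers of the modular curve (Habegger [Ha1]) and in Siegel varieties (Qiu [Qi]). Habegger showed that no uniform bound holds for general CM points, and asked for a weaker one. For distances between CM points on Shimura curves, see [Ro].

**(C)** If $X$ is a divisor, can infinitely many special points be $S$-integral with respect to $X$? This is the modular form of Ih's conjecture [BIR]. On the $j$-line, only finitely many singular moduli are units [Ha2], or even $S$-units [HMR]. In higher dimension, (C) runs into (B), because one exceptionally close conjugate can dominate the product formula.

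### 1.2 Characteristic $p$

Breuer [Br] formulated (A) for Drinfeld modular varieties, and settled it for curves and for CM points that are well behaved at a fixed prime. Hubschmid [Hu] treated all CM points with separable CM field. For products of curves, see also [BNS]. On (C), Anglès, Armana, Bosser and Pazuki [AABP] proved that only finitely many rank two singular moduli are units. The corresponding question for an arbitrary finite set $S$ is recorded as open in [BPP].

This paper addresses (B) and (C) in arbitrary rank; full statements are in §2.3. Let $h(x)$ be the logarithmic CM height of $x$, which plays the role of the logarithm of the discriminant. Liouville's inequality bounds $-\log\operatorname{dist}(x,X)$ by a quantity exponential in $h(x)$. We prove a bound *polynomial* in $h(x)$. We also prove a tail estimate for the Galois orbit, which makes the mean proximity polynomial in $\log h(x)$. This gives an asymptotic formula for the norms of CM values of modular functions, and finiteness in (C) under explicit hypotheses. One step of the proof is (A) itself, including inseparable CM fields.

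The strategy is as follows. A CM point abnormally close to $X$ is replaced by a nearby point of $X$ which is generic in a variety $X'$ of small degree. We must show that $X'$ is special. Endomorphisms and isogenies of the CM point give functions of Anderson's variable $t$, and we count how many of their first $J$ Taylor coefficients are algebraically independent. An auxiliary polynomial, evaluated on a high Frobenius twist at $t=\theta$, gives an upper bound in terms of $\dim X'$. Monodromy gives a lower bound in terms of the smallest special subvariety containing $X'$. For large $J$ the two bounds are compatible only if $X'$ is special.

Several ingredients have known antecedents:

- Twisting, and the invariance of a variety of relations, come from Mahler's method [Ni] and from [ABP].
- Galois groups of jets of Drinfeld motives are studied in [NP], and jets are used to bound distances in [BV].
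- Ultraproducts appear in Scanlon's work on (B) for torsion points [Sc].
- Moving CM points by small primes goes back to Edixhoven and Yafaev (see [Br]). We use it in the expander form of [JMV].
- The passage from (B) to (C) follows the pattern of [Ha2].

### 1.3 Layout

Section 2 collects background and states the main results. Sections 3 and 4 develop approximate points and approximate homomorphisms. Section 5 proves the two estimates for jets, and Section 6 turns them into criteria for specialness. The main results are proved in Section 7.

### 1.4 Notation and conventions

Our general reference for Drinfeld modules is [Go].

- $K$ is a global function field of characteristic $p$ with constant field $\mathbb F_q$, and $A$ is the ring of functions regular away from a place $\infty$.
- $v$ is any place of $K$, and $\bar K\subset\mathbb C_v$ is a fixed embedding.
- Logarithms are to base $q$, and $\operatorname{ord}=-\log|\cdot|_v$ is normalised so that the product formula holds. The order of a tuple, matrix or polynomial is the least order of an entry.
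- An endomorphism is identified with its derivative, so $\operatorname{End}(\phi)\subset \operatorname{End}^0(\phi)=\operatorname{End}(\phi)\otimes K\subset\bar K$.
- The *degree* of an isogeny is its degree in $\tau$. Its *size* is the cardinality of its kernel.
- $C$ denotes a constant which may change from line to line.

Unless stated otherwise, $A=\mathbb F_q[\theta]$, and $M^r$ is the coarse moduli space of rank $r$ Drinfeld modules over $\bar K$. We write $\phi_\theta=\theta+g_1\tau+\dots+g_r\tau^r$, and call $\phi$ *monic* if $g_r=1$. Points of $M^r$ are represented by monic modules.

## 2 Drinfeld modular varieties

### 2.1 Special subvarieties

Let $\Lambda$ be the lattice of a point of $M^r$, and let $L'$ be a subfield of its endomorphism field, of degree $r/r'$ over $K$. The lattices which are $L'$-linearly isomorphic to $\Lambda$ form an irreducible closed subvariety of dimension $r'-1$. These are the *special* subvarieties [Br, §3], and we call $L'$ the *field* of the subvariety. Through a given point there is one for each subfield $L'$, and it grows when $L'$ shrinks.

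The locus $Z_\alpha=\{x:\alpha\in\operatorname{End}(x)\}$ is closed, and its components are special with field $K(\alpha)$.

A monic module $\phi$ is *special-generic* if it is a generic point, over $\bar K$, of a special subvariety. With $r'=r/[\operatorname{End}^0(\phi):K]$, this means that its coefficients have transcendence degree $r'-1$ over $K$. Otherwise the transcendence degree is at most $r'-2$.

Finite extensions of $K$ are simple, so one of degree at most $r$ has at most $2^r$ intermediate fields.

### 2.2 Complex multiplication

Let $x$ have CM by an order $O$ of conductor $\mathfrak c$ in a field $L$ of genus $g(L)$. Its CM height [Br, §2.5] is $H_{\rm CM}(x)=q^{g(L)}|\mathfrak c|^{1/r}$. We put
$$h=h(x)=q^2+\log H_{\rm CM}(x).$$
We use the following facts; see [Hay] and [Br, §§2.4–2.5].

The point $x$ is integral over $A$ and defined over the ring class field $H_O$. This is an abelian extension of $L$, split at $\infty$, of conductor dividing $\mathfrak c$. Idèles act on the lattice of $x$ by multiplication, so the Galois orbit of $x$ over $L$ is a $\operatorname{Pic}(O)$-torsor. We call it simply an *orbit*. Monic models of its points, and all homomorphisms between them, are defined over a tame extension of $H_O$.

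Only finitely many $x$ have bounded $h$, and $\log|\operatorname{Pic}(O)|\asymp h$ for large $h$. By Riemann–Roch, $O$ contains a generator $\gamma$ of $L/K$ of degree $\ll h$.

**Lemma 2.1.** *Let $\Sigma$ be a subset of density $\eta$ in an orbit. Let $r\mid n$, and let $\mathcal P$ be the set of primes of $O$ of degree $n$ which are prime to $\mathfrak c$ and have residue degree one over $A$. Put $\delta=hnq^{-n/2}$. If $\delta/\eta$ is small enough, then:*

1. *$|\mathcal P|\asymp q^n/n$, and some $y\in\Sigma$ has $\mathfrak q*y\in\Sigma$ for at least $\eta|\mathcal P|/2$ primes $\mathfrak q\in\mathcal P$.*
2. *Each ideal class contains a proportion $\ll\delta+|\operatorname{Pic}(O)|^{-1}$ of $\mathcal P$.*

**Proof.** At most $r$ characters of $\operatorname{Pic}(O)$ factor through the degree, and these equal $1$ on $\mathcal P$. Weil's theorem gives the size of $\mathcal P$, and shows that every other character has mean $\ll\delta$ on $\mathcal P$. Fourier inversion gives (2). It also shows that a random pair $(y,\mathfrak q)$ has both $y$ and $\mathfrak q*y$ in $\Sigma$ with probability at least $\eta^2-C\delta\eta$, which gives (1). ∎

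### 2.3 Statement of the main results

In the first two theorems, $A$ and the level $\mathcal K$ are arbitrary. Let $X$ be a closed subvariety of $M=M_A^r(\mathcal K)_{\bar K}$. Fix a closed embedding of $M$ in an affine space, and generators $f_i$ of the ideal of $X$. Put
$$\lambda_X(y)=\max\big(0,\min_i\operatorname{ord}f_i(y)\big),\qquad B(y)=1+\max(0,-\operatorname{ord}y).$$
Thus $\lambda_X$ is the logarithmic proximity to $X$ at $v$, and $B$ is the proximity to the boundary. **If $v$ is finite, then $B$ is bounded on CM points.**

**Theorem 2.2.** *There is a constant $C$ such that every CM point $x\notin X$ satisfies*
$$\lambda_X(x)\le h(x)^C\,B(x).$$

**Theorem 2.3.** *There is a constant $C$ with the following property. For every CM point $x$ and every real $\ell\ge\log h(x)$, the proportion of $K$-conjugates $y$ of $x$ with*
$$y\notin X\quad\text{and}\quad\lambda_X(y)>\ell^{C}B(y)$$
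*is at most $q^{-\ell}$.*

Now let $A=\mathbb F_q[\theta]$ and $r\ge2$. Give $g_i$ the weight $q^i-1$, and let $f\in\bar K[g_1,\dots,g_r]$ be homogeneous of weight $k>0$. Then $j_f=f^{q^r-1}/g_r^{k}$ is a regular function on $M^r$. Every non-constant regular function has a power of this form with $g_r\nmid f$.

Let $\operatorname{ht}(x)$ be the mean, over the conjugates of a CM point $x$, of $(q^r-1)\log\max_i|g_i|_\infty^{1/(q^i-1)}$, computed on monic models. For a finite set $S\ni\infty$ of places and $z\in\bar K^\times$, let $\deg_S z$ be the degree of the prime-to-$S$ part of $N_{K(z)/K}(z)$, divided by $[K(z):K]$. It vanishes on $S$-units.

**Theorem 2.4.** *Suppose that $f(g_1,\dots,g_{\lceil r/2\rceil},0,\dots,0)\ne0$. There are finitely many fields $L_i$, with $1<[L_i:K]<r$, such that for each $S$ there is a constant $C$ with the following property. Let $x$ be a CM point with $j_f(x)\ne0$ and $h(x)\ge C$, whose CM field is separable over $K$ and contains no $L_i$. Then*
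$$\big|\deg_Sj_f(x)-k\operatorname{ht}(x)\big|\le(\log h(x))^C,\qquad \operatorname{ht}(x)\ge \frac{h(x)}{(\log h(x))^C}.$$
*In particular, $j_f(x)$ is an $S$-unit for only finitely many such $x$.*

If $r\ne p$ is prime, both conditions on the CM field hold automatically. If $r\le3$, the condition on $f$ just says $g_r\nmid f$. This gives the example in the abstract.

### 2.4 Matrices of homomorphisms

Let $t$ be a variable. The twist $G^{(k)}$ raises the coefficients of $G(t)$ to the power $q^k$. The motive of $\phi$ [An] has basis $1,\tau,\dots,\tau^{r-1}$. On row vectors, $\tau$ acts by $w\mapsto w^{(1)}\Phi$, where $\Phi=\Phi_\phi$ is the companion matrix with last row $g_r^{-1}(t-\theta,-g_1,\dots,-g_{r-1})$. The entries of $(t-\theta)\Phi^{-1}$ are polynomials in $t$, $\theta$ and the $g_i$.

Homomorphisms $\phi\to\psi$ correspond to polynomial matrices $U(t)$ with
$$U^{(1)}\Phi_\phi=\Phi_\psi U.\tag{2.1}$$
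The derivative of the homomorphism is $\partial U=U(\theta)_{11}$. It is the eigenvalue of $U(\theta)$ on the first standard column vector, which spans the right kernel of $\Phi(\theta)$. For an isogeny of degree $n$ between monic modules, $\det U\in\mathbb F_q[t]$ has degree $n$, and the entries of $U$ have degree $\ll n+1$. For any valuation and any $U\neq0$, (2.1) gives
$$\operatorname{ord}\Phi_\psi+\operatorname{ord}\Phi_\phi^{-1}\le(q-1)\operatorname{ord}U\le-\operatorname{ord}\Phi_\phi-\operatorname{ord}\Phi_\psi^{-1}.\tag{2.2}$$

The row vector $g=(g_1,\dots,g_r)$ satisfies $g\Phi=(t-\theta,0,\dots,0)$. For $k\ge1$ put
$$\Pi_k(\phi)=g\cdot\big(\Phi^{(k-1)}\cdots\Phi^{(1)}\big)^{-1}\Big|_{t=\theta}.$$
This is a rational function of $(\theta,g)$ of degree $\ll q^k$. From (2.1) we get
$$\Pi_k(\psi)\,U^{(k)}(\theta)=\partial U\cdot\Pi_k(\phi).\tag{2.3}$$

### 2.5 The boundary

Let $v=\infty$. Scale $\phi$ so that $\min_i\operatorname{ord}g_i=0$, and put $B_i=1+\min_{j\ge i}\operatorname{ord}g_j$. Then $B_r\asymp B$. Let $\mu_1\le\dots\le\mu_r$ be the successive minima of the lattice $\Lambda$, and put $N_i=\mu_i^i/(\mu_1\cdots\mu_i)$.

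**Lemma 2.5.** *We have $B_i\ll N_i$ and $B_r\asymp N_r$. For CM points, $\log B\ll h$.*

**Proof.** Let $\omega_1,\dots,\omega_r$ be a successive minimum basis and put $e_i=e_\Lambda(\omega_i/\theta)$. A non-zero $\mathbb F_q$-combination $z$ of the $\omega_i/\theta$ satisfies $|z-\omega|=\max(|z|,|\omega|)$ for all $\omega\in\Lambda$. Hence
$$\log|e_\Lambda(z)|=\log|z|+\sum_{0<|\omega|<|z|}\log|z/\omega|.$$
There are $\asymp\prod_j\max(1,R/\mu_j)$ lattice points of absolute value at most $R$, so $1+\log|e_i/e_1|\asymp N_i$. Our scaling gives $|e_1|\asymp1$.

If $\mu_j<\mu_{j+1}$ or $j=r$, the Newton polygon of $\phi_\theta$ gives $|g_j|=|\theta|/\prod|e|$, where $e$ runs over the non-zero $\mathbb F_q$-combinations of $e_1,\dots,e_j$. So $1+\operatorname{ord}g_j\asymp N_j$. The first such $j\ge i$ has $N_j=N_i$, which proves the first assertion.

For a CM point the vectors $\gamma^j\omega_1$ with $j<r$ are independent, so $\log(\mu_r/\mu_1)\ll h$. ∎

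## 3 Approximate points

### 3.1 Orders of magnitude

We shall argue with sequences of counterexamples. Fix a non-principal ultrafilter on $\mathbb N$. From now on objects are sequences, with the index suppressed, and assertions are meant for a set of indices in the ultrafilter. Constants, lengths of tuples, and objects called *fixed* do not depend on the index.

There are two real parameters, $\ell\ge2$ and $\beta\ge1$. A real number is *moderate* if it is at most $\ell^C$ for some constant $C$. An element $z$ of a valued extension of $\mathbb C_v$ is

- *bounded* if $\operatorname{ord}z\ge-\beta\ell^C$ for some $C$;
- *negligible* if $\operatorname{ord}z\ge\beta\ell^C$ for every $C$;
- a *unit* if it is bounded and not negligible.

We write $z\approx z'$ if $z-z'$ is negligible. For families, these notions are meant uniformly. Bounded elements modulo negligible ones form a field. Polynomials over $\mathbb F_q$ of moderate degree preserve boundedness, and respect $\approx$ on bounded arguments. So does the $k$-th twist when $q^k$ is moderate.

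Suppose that each of countably many increasingly strong inequalities can be satisfied. Then all can be satisfied at once, by moving through them slowly as the index grows. We call this *diagonalising*.

### 3.2 Moderate points

We work in an algebraically closed valued extension of $\mathbb C_v$. A bounded tuple $u=(u_1,\dots,u_d)$ is *free* if it is algebraically independent over $\mathbb F_q$ and no non-zero polynomial over $\mathbb F_q$ of moderate degree is negligible at $u$. The element $\theta$ is free. If $u$ is free in $\mathbb C_v$, then $(u,t)$ is free for the Gauss valuation.

A tuple is *moderate* over $u$ if each coordinate is a root of a non-zero polynomial in $\mathbb F_q[u,T]$ of moderate total degree. Equivalently, each coordinate has moderate degree over $\mathbb F_q(u)$ and moderate Weil height with respect to the divisors of $\mathbb P^d$. Sums, products and quotients of elements moderate over $u$ are moderate over $u$.

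A finite collection of Drinfeld modules is called moderate if its coefficients are moderate over one free tuple with $u_1=\theta$.

For a bounded tuple $y$, let $\operatorname{tr}(y)$ be the largest number of its coordinates at which no non-zero polynomial over $\mathbb F_q$ of moderate degree is negligible.

**Lemma 3.1.**

1. *Non-zero moderate elements are units. The $\mathbb F_q$-locus of a moderate tuple has moderate degree.*
2. *A moderate tuple which is $\approx$ a point of an $\mathbb F_q$-variety of moderate degree lies on that variety.*
3. *Given a free tuple $u$ and a bounded tuple $y$, there is $y'\approx y$ which is moderate over a free extension of $u$. We have $\operatorname{tr}(y)=\operatorname{trdeg}\mathbb F_q(y')$.*

**Proof.** **(1)** The coefficients of the minimal polynomial over $\mathbb F_q[u]$ are bounded, and the first and last are units. The second assertion follows from Bézout's theorem.

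**(2)** The variety is cut out by polynomials of moderate degree. Their values at the tuple are moderate and negligible, hence zero.

**(3)** Adjoin to $u$ a maximal set of coordinates of $y$ admitting no approximate relation of moderate degree. Perturb these negligibly so that the enlarged tuple $u'$ is algebraically independent. Every other coordinate satisfies $P(u',y_j)\approx0$ for some non-zero $P$ of moderate degree. The leading coefficient of $P(u',T)$ is a unit, so one of its moderately many roots is $\approx y_j$. The formula for $\operatorname{tr}$ follows from (1). ∎

### 3.3 Endomorphisms and isogenies

We use the isogeny theorem of David and Denis [DD, Théorème 1.3]. If two isogenous rank $r$ modules are defined over an extension of $K$ of degree $D$, and their coefficients have height at most $H\ge1$, then they are linked by an isogeny of size at most $c(r,q)(DH)^{10(r+1)^7}$.

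**Lemma 3.2.** *Let $\phi,\psi$ be monic and moderate over $u$.*

1. *$\operatorname{End}(\phi)$ contains a generator of $\operatorname{End}^0(\phi)$ of moderate degree. The entries of its matrix, and their hyperderivatives in $t$, are moderate over $(u,t)$.*
2. *If $\phi$ and $\psi$ are isogenous, they are linked by an isogeny of moderate size.*

**Proof.** **(1)** The endomorphisms are defined over a field $F$ of moderate degree over $\mathbb F_q(u)$. Apply the lower bound in (2.2) at every place of $F$ above a divisor of $\mathbb P^d$. The elements of $F$ obeying all these bounds form an $\mathbb F_q$-vector space $V$ of elements of moderate height. Counting their minimal polynomials shows that $\dim V$ is moderate.

All endomorphism matrices have entries in $V[t]$. So (2.1) is a linear system over $\mathbb F_q[t]$ in $r^2\dim V$ unknowns, with coefficients of degree at most one. By Cramer's rule its solutions have an $\mathbb F_q(t)$-basis of moderate degree. A combination with coefficients of bounded degree avoids the at most $2^r$ proper subfields. The last assertion follows from the same local bounds.

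**(2)** Suppose there is no isogeny of size at most $N$. There are at most $N^C$ quotients of $\phi$ by submodules of that size, and their coefficients have degree and height at most $(\ell N)^C$. For each quotient choose, from a fixed set of generators of the coordinate ring of $M^r$, an invariant distinguishing it from $\psi$.

Consider the resulting differences of invariants, together with the non-zero coefficients of $\phi$ and $\psi$. Multiply the first and last coefficients of all their minimal polynomials. We obtain a non-zero polynomial in $u$ of degree at most $(\ell N)^C$. Specialise $u_2,\dots,u_d$ to elements of $A$ of degree $\ll\log(\ell N)$ at which it does not vanish.

The specialised modules are isogenous, but not by an isogeny of size at most $N$. They have moderate degree over $K$ and height at most $\ell^C\log N$. The isogeny theorem gives $N\le(\ell\log N)^C$, so $N$ is moderate. ∎

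## 4 Approximate homomorphisms

In this section all modules are monic of rank $r$, with bounded coefficients. An *approximate homomorphism* is a bounded polynomial matrix of moderate degree satisfying (2.1) up to a negligible error. By (2.2), the matrix of any non-zero element of $\operatorname{Hom}(\phi,\psi)\otimes K$ is bounded and has bounded inverse, whatever its degree.

Let $\mathbb L$ be the field of bounded elements of $\mathbb C_v(t)$ modulo negligible ones. An element of $\mathbb L$ fixed by twisting is represented by an element of $\mathbb F_q(t)$. Indeed, a representative has order $\ge0$ and reduction in $\mathbb F_q(t)$, and $\operatorname{ord}(z^{(1)}-z)=\operatorname{ord}z$ when $\operatorname{ord}z>0$.

Applying this to the characteristic polynomial, we see that the derivative of an approximate endomorphism is $\approx$ a root of a monic polynomial in $A[T]$ of degree $r$ with coefficients of moderate degree.

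### 4.1 Rigidity

**Lemma 4.1.**

1. *An approximate homomorphism $U$ with $\partial U\approx0$ is negligible.*
2. *An element of $\operatorname{Hom}(\phi,\psi)\otimes K$ whose matrix is $\approx$ a polynomial matrix is a homomorphism.*
3. *Let $\phi$ have CM, and let $U_\gamma$ be the matrix of $\gamma$. Then $\mathbb L^r$ has no proper non-zero subspace stable under $U_\gamma$ and $\tau$. An approximate endomorphism commuting with $U_\gamma$ over $\mathbb L$ is $\approx$ an endomorphism.*

**Proof.** **(1)** Let $m$ be the first row of $U$, viewed in the motive of $\phi$. The other rows are $\approx\tau^jm$, and $\psi_\theta\, m\approx tm$. Write $m=\sum c_ib_i$, where $b_{rn+j}=t^n\tau^j$ for $0\le j<r$. Now $\tau b_i$ is $b_{i+1}$ plus a bounded combination of at most $r$ preceding basis elements. Comparing coefficients of $b_{i+r}$ shows that $c_i^{q^r}-c_i$ is $\approx$ a bounded combination of the $c_{i'}^{q^j}$ with $i'>i$ and $j\le r$.

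Descend on $i$. As long as the higher coefficients are negligible, $c_i$ is $\approx$ an element of $\mathbb F_{q^r}$. Each of the moderately many steps loses at most $\beta\ell^C$ in order. So either $m\approx0$, or $m\approx c_nb_n+(\text{lower terms})$ with $c_n$ a unit.

In the second case the coefficient of $t^n$ in $\det U$ is a unit. Since $\det U$ is fixed by twisting in $\mathbb L$, it is $\approx$ a non-zero element of $\mathbb F_q[t]$ of moderate degree. Thus $\det U(\theta)$ is a unit, contradicting $\partial U\approx0$.

**(2)** Let $V$ be the matrix and $a(t)$ its least denominator. Suppose a prime $\mathfrak p$ divides $a$. At the roots $\zeta$ of $\mathfrak p$, the matrices $(aV)(\zeta)$ are negligible and not all zero. Let $\mu$ be their least order. The matrices $\Phi(\zeta)^{\pm1}$ are uniformly bounded, so (2.1) gives $\mu\ge q\mu-\beta\ell^C$. This is impossible.

**(3)** The characteristic polynomial of $U_\gamma$ is the minimal polynomial of $\gamma$, with $\theta$ replaced by $t$. Over $\bar{\mathbb F}_q(t)$ it is a product of distinct irreducible factors, permuted cyclically by twisting. They stay irreducible over $\mathbb L$, as one sees by reducing a factorisation modulo the maximal ideal. This proves the first assertion.

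A matrix commuting with $U_\gamma$ has the form $\sum_{j<r}c_jU_\gamma^j$. If it also commutes with $\tau$, the $c_j$ are fixed by twisting. So it is $\approx$ the matrix of an element of $L$, and (2) applies. ∎

### 4.2 Good points

We call $\phi$ *good* if each of its approximate endomorphisms is $\approx$ an endomorphism. We note two consequences.

- If $\psi$ is linked to a good $\phi$ by an isogeny of moderate degree, then every approximate homomorphism $\phi\to\psi$ is $\approx$ a homomorphism. To see this, compose with an isogeny $\psi\to\phi$ and use Lemma 4.1(2).
- If $\phi'\approx\phi$ with $\phi$ good, and $\alpha\in\operatorname{End}(\phi')$ has moderate degree, then $\alpha\in\operatorname{End}(\phi)$. Indeed, $\alpha$ is $\approx$ an element of $\operatorname{End}(\phi)$ of the same degree, and the two are equal by Lemma 3.1(1).

**Proposition 4.2.** *Assume $\ell\ge\log h$.*

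1. *If $h$ is moderate, every bounded CM point is good.*
2. *Let $\Sigma$ be a bounded subset of an orbit, of density $\eta$, with $\log(1/\eta)$ moderate. Then $\Sigma$ has a subset of density at least $\eta/2$ consisting of good points.*

**Proof.** **(1)** The commutator of $U_\gamma$ with an approximate endomorphism has moderate degree and negligible derivative. Apply Lemma 4.1(1) and (3).

**(2)** Suppose first that every $y\in\Sigma$ has an approximate endomorphism $U_y$ with derivative $\approx\alpha$, for a single $\alpha$ of the kind described before §4.1. We claim that $\alpha\in O$.

Apply Lemma 2.1 with a sufficiently large moderate $n$. For each resulting $\mathfrak q$, let $V$ be the matrix of $y\to\mathfrak q*y$. Then $\det V$ generates $\mathfrak p=\mathfrak q\cap A$, written in the variable $t$. By Lemma 4.1(1), $VU_y\approx U_{\mathfrak q*y}V$. Choose $a\in A$ with $\gamma-a\in\mathfrak q$, so that $U_\gamma-a(t)=V'V$ for a homomorphism $V'$. The commutator $\Delta=[U_\gamma,U_y]$ satisfies
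$$\Delta\approx(V'U_{\mathfrak q*y}-U_yV')\,V.$$
Since $V$ intertwines the actions of $\gamma$, every $\Delta U_\gamma^j$ is likewise $\approx$ a bounded polynomial matrix times $V$.

Stack the matrices $\Delta U_\gamma^j$ for $j<r$. Each $r\times r$ minor is negligible at the roots of all these primes $\mathfrak p$. The minor has degree $\ll h+\ell^C$, and for our choice of $n$ there are more roots than that. Lagrange interpolation over $\bar{\mathbb F}_q$ shows that the minor is negligible. So the rows span a proper subspace of $\mathbb L^r$ stable under $U_\gamma$ and $\tau$. By Lemma 4.1(3), $\Delta\approx0$ and $\alpha\in O$.

Now for fixed $a,b\in\mathbb N$ let $\Sigma_{a,b}$ be the set of $y\in\Sigma$ for which there is a matrix $U$ such that:

- $\deg U\le\ell^a$ and $\operatorname{ord}U\ge-\beta\ell^a$;
- (2.1) and $\partial U=\alpha$ hold to order $\beta\ell^b$, where $\alpha\notin O$ is a root of a monic polynomial of degree $r$ with coefficients of degree at most $r\ell^a$.

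For each $a$ there is $b(a)$ such that $\Sigma_{a,b(a)}$ has density at most $2^{-a-2}\eta$. Otherwise we could diagonalise in $b$, select the most frequent of the $q^{O(\ell^a)}$ values of $\alpha$, and contradict the claim.

Remove the sets $\Sigma_{a,b(a)}$, diagonalising in $a$. At the remaining points, every approximate endomorphism has derivative $\approx$ an element of $O$ of moderate degree. These points are good by Lemma 4.1(1). ∎

## 5 Jets

### 5.1 Mild fields

A finite extension $E/K_v$ is *mild* if its inseparable degree $p^{e_0}$ is moderate and the different of its separable part $E_0=E^{p^{e_0}}$ over $K_v$ has order at most $\beta\ell^C$. A compositum of two mild fields is mild. So is a separable extension of a mild field whose relative different has order at most $\beta\ell^C$.

**Lemma 5.1.** *Consider an orbit, and let $\mathfrak P$ be the place of $L$ induced by $\mathbb C_v$. Suppose that the conductor exponent of $H_O/L$ at $\mathfrak P$ is moderate. Then the coefficients of the matrices of all homomorphisms between bounded members of the orbit are $\approx$ elements of one mild field. If $h$ is moderate, they lie in one mild field containing $L$.*

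**Proof.** They lie in a separable extension $E'/L_{\mathfrak P}$ whose different has moderate order. If $h$ is moderate then $L_{\mathfrak P}$ is mild, and so is $E'$.

In general write $L_{\mathfrak P}=\mathbb F((\varpi))$. Delete the negligible coefficients from the Eisenstein polynomial of $\varpi$ over $K_v\mathbb F$. The new polynomial has a root $\varpi'\approx\varpi$. It has the form $Q(T^{p^e})$ with $Q$ separable and Eisenstein. The non-zero terms of $Q'(\varpi'^{p^e})$ are units of distinct orders, so $\mathbb F((\varpi'))$ is mild.

The isomorphism $\varpi\mapsto\varpi'$ moves bounded elements negligibly. Apply Hensel's lemma to the minimal polynomial of a generator of the integers of $E'$. This extends the isomorphism to $E'$ with the same property, and its image is mild. ∎

### 5.2 An upper bound

Let $L\subset\mathbb C_v$ be generated over $K$ by an endomorphism of moderate degree. Let $\mathbb F_{q^{n_0}}$ be its constant field and $p^e$ its inseparable degree. Then $L$ is separable over $\mathbb F_q(\vartheta)$, where $\vartheta=\theta^{1/p^e}$.

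Let $\tilde L$ be a copy of $L$, written $\alpha\mapsto\tilde\alpha$, in which $\theta$ and $\vartheta$ are called $t$ and $s$. Put
$$\mathcal F=\operatorname{Frac}\big(\tilde L\otimes_{\mathbb F_{q^{n_0}}}\mathbb C_v\big).$$
This is the function field of a curve of moderate genus, with a point $\xi:\tilde\alpha\mapsto\alpha$. The degree of a function is its number of poles. Twists $G^{(k)}$ are defined when $n_0\mid k$, and we use only such $k$.

The Gauss valuation extends uniquely to $\mathcal F$, since the residue field $\tilde L\bar{\mathbb F}_q$ has full degree. The hyperderivatives $\partial_i$ with respect to $s$ commute with twisting and do not decrease orders.

Let $\Omega$ be an algebraic closure of the completion of $\mathcal F$. For a fixed multiple $J$ of $p^e$, put
$$R=\Omega[\varepsilon]/(\varepsilon^J),\qquad R_0=\Omega[\varepsilon^{p^e}]\subset R,\qquad \operatorname{jet}G=\sum_{i<J}(\partial_iG)\varepsilon^i.$$
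The map $\operatorname{jet}$ is a ring homomorphism, and it sends $\mathbb C_v(t)$ into $R_0$.

Let $E\supset L$ be mild, and let $D_i$ be the hyperderivatives with respect to $\vartheta$ on the local field $E_1=E_0(\vartheta)$.

**Lemma 5.2.** *For moderate $i$, the operator $D_i$ preserves boundedness and negligibility.*

*Let $G\in\mathcal F$ be defined over $E$, and let $q^k>p^{e_0}(1+\deg G)$ be moderate. Then $G^{(k)}$ is regular at $\xi$. Its value there is bounded if and only if $G$ is bounded, and negligible if and only if $G$ is negligible. Moreover*
$$D_i\big(G^{(k)}(\xi)\big)=(\partial_iG)^{(k)}(\xi)\qquad(i<q^k/p^{e_0}).\tag{5.1}$$

**Proof.** Let $\varpi$ be a uniformiser of $E_1$. The substitution $\varpi\mapsto\varpi(1+T)$ does not decrease the orders of coefficients. It sends $\vartheta$ to $\vartheta+a_1T+\cdots$, where $a_1$ is a unit by mildness. Inverting this series shows that $D_i$ decreases orders by at most $i\beta\ell^C$.

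The coefficients of $G^{(k)}$ are $(q^k/p^{e_0})$-th powers in $E_1$, so they are constants for the $D_i$ in question. This gives (5.1) whenever $G^{(k)}$ is regular at $\xi$.

If $G\in E[s]$, then (5.1) recovers all Taylor coefficients of $G^{(k)}$ at $\vartheta$ from its value there. This proves the lemma for polynomials, and hence for $G\in E(s)$.

In general, let $T^m+a_1T^{m-1}+\dots+a_m$ be the minimal polynomial of $G$ over $E(s)$. Then $\deg a_j\le\deg G$ and $\operatorname{ord}a_j\ge j\operatorname{ord}G$. So $G^{(k)}(\xi)$ is finite, and is bounded or negligible when $G$ is. For the converses, apply this to $1/G$. ∎

**Proposition 5.3.** *Let $W\in\mathcal F^m$ be bounded, of moderate degree, and defined over a mild field. Suppose there is a constant $C$ such that, for every moderate $q^k\ge\ell^C$, the point $(\theta,W^{(k)}(\xi))$ is $\approx$ a point of an $\mathbb F_q$-variety of dimension at most $d+1$ and degree at most $q^{Ck}$. Then*
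$$\operatorname{tr}(\operatorname{jet}W)\le dJ+O(1),$$
*where the implied constant does not depend on $J$.*

**Proof.** Put $y=W^{(k)}(\xi)$, and choose $y'\approx y$ moderate over a free tuple containing $\vartheta$. By Lemma 3.1(2), $(\vartheta,y')$ lies on a variety as in the statement. Passing a bounded number of times to components and singular loci, we may assume that it is a smooth point.

There are then $m-d$ polynomials $P_j$ over $\mathbb F_q$ which vanish at $(\vartheta,y')$ and have independent differentials there. Their degrees are at most $q^{C'k}$, with $C'$ independent of $k$ and $J$.

Since $P_j(\vartheta,y)\approx0$, also $D_i(P_j(\vartheta,y))\approx0$. The case $i=1$ shows that the $\vartheta$-column of the Jacobian is approximately a bounded combination of the other columns. So some maximal minor in the variables $y$ is a unit.

We can therefore solve successively for the $D_i$ of the corresponding $m-d$ coordinates. Up to $\approx$, all $D_iy_j$ with $0<i<J$ become rational functions of $(\vartheta,y)$ and of $d(J-1)$ further variables. Their common denominator is a power of the minor. Their degrees are $\ll_Jq^{C'k}$ in $(\vartheta,y)$ and $\ll_J1$ in the further variables.

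Select any $n$ of these $D_iy_j$. We seek a non-zero polynomial $Q$ over $\mathbb F_q$ in them, of degree at most $\delta=q^{k/2}$, which vanishes identically after the above substitution. There are $\gg_J\delta^n$ unknown coefficients and
$$\ll_J(\delta q^{C'k})^{m+1}\delta^{dJ}=\delta^{\,dJ+(m+1)(2C'+1)}$$
linear conditions. So $Q$ exists if $n\ge dJ+(m+1)(2C'+1)+1$ and $q^k$ is a sufficiently large power of $\ell$.

Let $G$ be $Q$ evaluated at the selected $\partial_iW_j$. By (5.1), $G^{(k)}(\xi)\approx0$. But $\deg G\ll_J q^{k/2}\ell^C$, so Lemma 5.2 applies when $q^k$ is a large power of $\ell$. It gives $G\approx0$. Thus any $n$ of the $\partial_iW_j$ with $0<i<J$ satisfy an approximate relation. ∎

### 5.3 Monodromy

We use three published results.

- **Openness** [Pi1, Theorems 0.1, 0.2]. Let $\phi$ have generic characteristic over a finitely generated field over which $L'=\operatorname{End}^0(\phi)$ is defined. Its Galois image is open in $\prod_{\mathfrak P}\mathrm{GL}_{r'}(L'_{\mathfrak P})$ for every finite set of finite places $\mathfrak P$.
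- **Compact subgroups** (a case of [Pi2, Main Theorem 0.2]). Let a compact subgroup of a finite product $\prod\mathrm{GL}_{r'}(E_j)$, with $r'\ge2$ and $E_j$ local fields, have open projections. Then either it contains an open subgroup of $\prod\mathrm{SL}_{r'}(E_j)$, or two of its projections to $\mathrm{PGL}_{r'}$ agree up to an isomorphism of local fields, conjugation and possibly duality.
- **The Tate conjecture** (Taguchi, Tamagawa; see [Ta]). Over a finitely generated field, modules with isomorphic rational Tate modules are isogenous.

For pairs of modules, compare the next lemma with [DF].

**Lemma 5.4.** *Let $\phi_0,\dots,\phi_n$ be pairwise non-isogenous modules of rank $r$ over a finitely generated extension of $K$, all with the same endomorphism field $L'$ of degree $r/r'$, where $r'\ge2$. Then their joint $\theta$-adic Galois image contains an open subgroup of $\prod_i\prod_{\mathfrak P\mid\theta}\mathrm{SL}_{r'}(L'_{\mathfrak P})$.*

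**Proof.** After isogenies and a finite extension, they are rank $r'$ modules over the integers of $L'$. If the lemma fails, two representations $\rho_{i,\mathfrak P}$ and $\rho_{j,\mathfrak Q}$ are related as above by an isomorphism $\iota:L'_{\mathfrak P}\to L'_{\mathfrak Q}$. By openness, $i\ne j$.

Let $z$ be a closed point of a model with good reduction, lying over the place $\mathfrak p_z$ of $L'$. By [Go, §4.12], Frobenius at $z$ has characteristic polynomial over $L'$, independent of $\mathfrak P$. Its eigenvalues are units outside $\mathfrak p_z$ and $\infty$, and have equal absolute values at $\infty$. Its determinant generates $\mathfrak p_z^{[k(z):k(\mathfrak p_z)]}$. Hence
$$a_i(z)=\operatorname{Tr}\rho_i(\mathrm{Fr}_z)\cdot\operatorname{Tr}\rho_i(\mathrm{Fr}_z^{-1})\in L'$$
has no pole except $\mathfrak p_z$. Also $\iota(a_i(z))=a_j(z)$.

By openness and Chebotarev, the closure of the set of $a_i(z)$ has non-empty interior in every finite product of completions at finite places. So these elements generate the field $L'$, and $\iota$ restricts to an automorphism of $L'$, necessarily of finite order.

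For $z$ in a set of density one, $a_i(z)$ is non-constant, so $\iota$ fixes $\mathfrak p_z$. For $z$ in a set of density one, $\mathfrak p_z$ is split over the fixed field of $\iota$. Hence $\iota=1$ and $\mathfrak P=\mathfrak Q$.

Thus $\rho_j$ is $\chi\otimes\rho_i$ or $\chi\otimes\rho_i^\vee$ for a character $\chi$. In the second case, for $z$ in a set of density one, $\chi(\mathrm{Fr}_z)$ is a quotient of traces and so lies in $L'$, while its $r'$-th power has valuation $2$ at $\mathfrak p_z$. So $r'=2$, and we are in the first case after all. In the first case, determinants show that $\chi$ has finite order. This contradicts the Tate conjecture over a finite extension. ∎

We now consider moderate monic modules in one of two situations. Let $F$ be the field generated over $K$ by their coefficients.

**(I)** There is one module, with endomorphism field $L'$. Let $N$ be its motive, and $G$ the algebraic group of $L'$-linear automorphisms of $N$.

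**(II)** The modules are as in Lemma 5.4. Let $N$ be the space of $n$-tuples of $r\times r$ matrices, with $\tau(V_i)=(\Phi_i^{-1}V_i^{(1)}\Phi_0)$. Let $G$ be the product, over $i\ge1$, of the groups of $L'$-linear automorphisms of $L'$-determinant one of the motive of $\phi_i$. It acts by left multiplication.

In both cases $G(R_0)$, formed by base change along $\operatorname{jet}$, acts on $N\otimes R$.

**Proposition 5.5.** *Let $\nu\in N\otimes\mathcal F$ be bounded, with one coordinate equal to $1$, and suppose $\tau^{n_0}\nu\approx c\nu$ for a unit $c$. Let $z\approx\operatorname{jet}\nu$ be moderate over a free extension of $(u,t)$. Then the Zariski closure $Z$ of $R\cdot z$ over $\overline{F(t)}$ is stable under $G(R_0)$.*

**Proof.** Let $\Phi_N$ be the matrix of $\tau^{n_0}$, and let $b$ be the tuple consisting of $\theta$, $t$ and the coefficients of the modules. The locus of $(b,z)$ is cut out by polynomials over $\mathbb F_q$ of moderate degree. They are negligible at $(b,\operatorname{jet}\nu)$, hence also at its $n_0$-th twist.

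That twist is $\approx(b^{(n_0)},z_1)$, where $z_1$ is $z\operatorname{jet}(\Phi_N)^{-1}$ rescaled to have the distinguished coordinate $1$. This tuple is moderate, so it satisfies the equations exactly. Consequently the ideal $I$ of $R\cdot z$ over $F(t)$ is stable under
$$Q(T)\longmapsto Q^{(n_0)}\big(T\operatorname{jet}(\Phi_N)^{-1}\big).$$

The $\theta$-power torsion gives an invertible matrix $\Psi$ over $F^{\rm sep}[[t]]$ with $\Psi^{(n_0)}=\Phi_N\Psi$. Galois acts by $\Psi\mapsto\Psi\rho$, where $\rho$ is the $\theta$-adic representation.

In the coordinates $T\operatorname{jet}(\Psi)$, the operator above simply twists coefficients. So in each degree, the span of $I$ over $F^{\rm sep}((t))$ has a reduced echelon basis defined over $\mathbb F_{q^{n_0}}((t))$. Both this basis and the original ideal are invariant under an open subgroup of the Galois group. Therefore $I$ is stable under $\operatorname{jet}(\Psi\rho\Psi^{-1})$ for $\rho$ in the image of that subgroup.

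The first $J/p^e$ Taylor coefficients of the elements of an open subset of $\mathbb F_q((t))$ are Zariski dense in affine space. To see this, write the elements as $\sum_{i<p^m}y_i^{p^m}t^i$ with $p^m\ge J$. In case (I), openness now shows that the stabiliser of $I$ contains $G(R_0)$. In case (II), Lemma 5.4 shows that it contains all the root subgroups, and these generate $G(R_0)$. As $G(R_0)$ is connected, it preserves each geometric component of the zero set of $I$. ∎

## 6 Two criteria for specialness

### 6.1 One CM point

The first criterion allows the module to degenerate to lower rank. This is needed only for Theorem 2.4.

**Proposition 6.1.** *Let $\phi$ be a CM module of rank $r$, with $h$ moderate. Suppose that its coefficients are bounded, that $g_a=1$, and that $g_i\approx0$ for $i>a$. If $a<r$, assume that $v=\infty$ and $L/K$ is separable. Let $\phi'\approx\phi$ be moderate and monic of rank $a$.*

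1. *The module $\phi'$ is special-generic.*
2. *If a fixed $\alpha$ lies in $\operatorname{End}(\phi')$, then $L$ contains a conjugate of $\alpha$.*

**Proof.** Form $\mathcal F$ from the CM field $L$. Choose $w\in\mathcal F^r$ with $wU_\gamma=\tilde\gamma w$, normalised so that a largest coordinate is $1$. By Cramer's rule and Lemma 5.1, $w$ has moderate degree and is defined over a mild field.

The plane curve $\det(T-U_\gamma)=0$ is reduced and defined over $\mathbb F_q$, hence smooth at its generic point. So the $\tilde\gamma$-eigenspace of $U_\gamma$ and the $\gamma$-eigenspace of $U_\gamma^{(k)}(\theta)$ are lines. With (2.3) this gives
$$\tau^{n_0}w=cw\quad(c\in\mathcal F^\times),\qquad w^{(k)}(\xi)\in\mathbb C_v\cdot\Pi_k(\phi).\tag{6.1}$$
As $\Phi^{-1}$ is bounded, $c$ is not negligible.

*Passing to rank $a$.* Let $\Theta$ be the bounded $r\times a$ matrix expressing $1,\dots,\tau^{r-1}$ in the motive of the truncated module $\theta+g_1\tau+\dots+g_a\tau^a$. Then $\Theta\approx\Phi^{-1}\Theta^{(1)}\Phi_{\phi'}$, and so $\Pi_k(\phi)\Theta^{(k)}(\theta)\approx\Pi_k(\phi')$. The last vector is bounded and not negligible.

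We claim that $w\Theta$ is not negligible. This is clear if $a=r$. Otherwise let $\omega$ be a shortest period, and put $F_\omega=\sum_n e_\Lambda(\omega/\theta^{n+1})t^n$. This series is bounded, because its largest coefficient is a smallest non-zero $\theta$-torsion point. The column $\mathbf F=(F_\omega^{(j)})_{j<r}$ satisfies $\mathbf F^{(1)}=\Phi\mathbf F$, and it is $\approx\Theta$ times the column of its first $a$ entries.

The solutions $U_\gamma^j\mathbf F$ with $j<r$ are independent over the field of constants $\mathbb F_q(t)$ of the twist. Hence they are independent over the completion of $\mathbb C_\infty(t)$. Since $wU_\gamma^j\mathbf F=\tilde\gamma^jw\mathbf F$, we get $w\mathbf F\ne0$. Now $(w\mathbf F)^{(n_0)}=c\,w\mathbf F$ shows that $w\mathbf F$ is not negligible, which proves the claim.

Let $\nu$ be $w\Theta$ divided by a largest coordinate. By (6.1), $\tau^{n_0}\nu$ is $\approx$ a unit multiple of $\nu$ in the motive $N$ of $\phi'$. For large moderate $q^k$, Lemma 5.2 shows that $\nu^{(k)}(\xi)$ is $\approx$ a unit multiple of $\Pi_k(\phi')$.

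**(1)** Let $d$ be the transcendence degree of $\phi'$ over $K$. Put $L'=\operatorname{End}^0(\phi')$ and $r'=a/[L':K]$. Map the locus of $(\theta,\phi')$ by $\theta$ and the ratios of the coordinates of $\Pi_k$. The image has dimension at most $d+1$ and degree at most $q^{Ck}$. By Proposition 5.3,
$$\operatorname{tr}(\operatorname{jet}\nu)\le dJ+O(1).$$

For the lower bound, take $z$ and $Z$ from Proposition 5.5. Write $z=\sum_{m<p^e}z_m\varepsilon^m$ with $z_m\in R_0^a$. The reductions $\bar z_m\in\Omega^a$ are linearly independent. This is clear if $e=0$. If $e>0$ then $a=r$, and the matrix $U_\vartheta$ of $\vartheta\in L$ satisfies $\nu U_\vartheta=s\nu$. Taking jets modulo $\varepsilon^{p^e}$ gives $\bar z_m(U_\vartheta-s)\approx\bar z_{m-1}$, where $\bar z_{-1}=0$. So the $\bar z_m$ form a Jordan chain modulo negligible elements.

The algebra $L'\otimes_K\Omega$ is monogenic, hence self-injective, and $N\otimes\Omega$ is free of rank $r'$ over it. The submodule $V$ generated by the $\bar z_m$ has dimension at least $p^e$. By injectivity, the restrictions to $V$ of the $L'$-linear endomorphisms of $N\otimes\Omega$ form a space of dimension $r'\dim V\ge r'p^e$.

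Therefore the image of $z$ under the $L'$-linear endomorphisms over $R_0$ has dimension at least $r'p^e\cdot J/p^e$. The group $G(R_0)$ is dense in these endomorphisms, so $\dim Z\ge r'J$. Hence
$$\operatorname{tr}(\operatorname{jet}\nu)\ge\dim Z-J\ge(r'-1)J.$$
Taking $J$ large gives $d\ge r'-1$.

**(2)** The usual recursion for the coefficients of an endomorphism expresses $U_\alpha$ as a fixed polynomial in the coefficients of $\phi'$. Substituting those of $\phi$ gives a matrix $U^\flat\approx U_\alpha$ over a mild field. By (2.3), $(\nu\wedge\nu U^\flat)^{(k)}(\xi)\approx0$. By Lemma 5.2, $\nu U_\alpha\approx\mu\nu$ for a bounded $\mu\in\mathcal F$.

Applying $\tau^{n_0}$ gives $\mu^{(n_0)}\approx\mu$. As in Section 4, $\mu$ is then $\approx$ an element of $\tilde L$. The valuation is trivial on $\tilde L$, so this element is an exact root of the minimal polynomial of $\alpha$, written in the variable $t$. ∎

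### 6.2 Many isogenous points

**Proposition 6.2.** *Let $\Sigma\subset M^r(\mathbb C_v)$ be a finite set of bounded good points whose cardinality is not moderate. Suppose that any two are linked by an isogeny of moderate degree. Suppose also that the coefficients of the matrices of all homomorphisms between them are $\approx$ elements of one mild field. Then some $y\in\Sigma$ is $\approx$ a moderate special-generic module.*

**Proof.** At most $N^C$ points are linked to a given one by an isogeny of size at most $N$. Diagonalising, we find $2^r(r^2+1)$ points $y_i\in\Sigma$, no two of which are linked by an isogeny of moderate size. Choose $\phi_i\approx y_i$, all moderate over one free tuple.

The $\phi_i$ are pairwise non-isogenous. Otherwise Lemma 3.2(2) would give an isogeny of moderate size between two of them. By goodness it would be $\approx$ an isogeny between the corresponding $y_i$, with the same determinant.

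Let $\alpha_i$ generate $\operatorname{End}^0(\phi_i)$, as in Lemma 3.2(1). By goodness, each $\alpha_i$ lies in the common endomorphism field of the $y_i$. After renumbering, $\phi_0,\dots,\phi_n$, with $n=r^2$, have the same endomorphism field $L'$, of degree $r/r'$. Suppose none of them is special-generic. Then $r'\ge2$, and each has transcendence degree at most $r'-2$.

Form $\mathcal F$ from $L'$. The matrix $U_{\alpha_i}-\tilde\alpha_i$ has rank $r-r'$. Choose a non-zero minor of that size. Cramer's rule gives a basis $\Gamma_i$ of the left kernel. It is an $r'\times r$ matrix with moderate entries, having the identity in a set $I_i$ of columns.

Let $V_i$ be the matrix of an isogeny $y_0\to y_i$ of moderate degree. Replace $U_{\alpha_i}$ and $V_i$ by approximations over a mild field, obtaining $\Gamma_i^\flat$ and $V_i^\flat$. Choose $r'$ columns $I_i'$ of $\Gamma_i^\flat V_i^\flat$ with unit determinant. Let $W_i$ be this square matrix divided by a largest entry, and put $W=(W_1,\dots,W_n)$.

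*Upper bound.* Let $q^k$ be large and moderate. By Lemma 5.2, the twisted minors have unit values at $\xi$. So (2.3) gives $\Pi_k(\phi_i)\approx\Pi_k(\phi_i)_{I_i}\Gamma_i^{\flat(k)}(\xi)$, and then
$$\Pi_k(\phi_i)_{I_i}\,W_i^{(k)}(\xi)\approx c_i\,\Pi_k(\phi_0)_{I'_i}$$
with $c_i$ a unit. Both row vectors are bounded and not negligible. After a negligible correction of one row, $W_i^{(k)}(\xi)$ is therefore a projective matrix sending one prescribed point of $\mathbb P^{r'-1}$ to another. Such matrices form a family of dimension $r'^2-r'$.

Letting $(\theta,\phi_0,\dots,\phi_n)$ vary over its locus, we see that Proposition 5.3 applies with
$$d=(r-1)+n(r'-2)+n(r'^2-r')=r-1+n(r'^2-2).$$

*Lower bound.* Apply Proposition 5.5 in case (II), with $\nu$ the tuple $(V_i)$ divided by a largest entry. Then $\operatorname{jet}W$ is $\approx$ the moderate tuple obtained from the matrices $\operatorname{jet}(\Gamma_i)z_i$ by selecting columns and normalising.

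The map $L'\otimes_KR_0\to R$ is surjective, since $\vartheta\in L'$. So $G(R_0)$ acts on the rows of these matrices through the whole of $\mathrm{SL}_{r'}(R)^n$. The stabiliser of an invertible projective matrix is $\mu_{r'}(R)$. If $p^b$ is the exact power of $p$ dividing $r'$, this group has dimension $J-\lceil J/p^b\rceil\le J-J/r$. Hence
$$\operatorname{tr}(\operatorname{jet}W)\ge n\big(r'^2-2+1/r\big)J=(d+1)J.$$
For large $J$ this contradicts the upper bound. ∎

**Corollary 6.3.** *Let $\Sigma$ be a finite set of pairwise non-isomorphic monic modules, of non-moderate cardinality, defined over a finite extension of $K_v$ of moderate inseparable degree. Suppose that any two are linked by an isogeny of moderate degree. Suppose also that all the points $(\theta,y)$ lie on an $\mathbb F_q$-variety $\mathcal X$ of moderate degree.*

*Then some $y\in\Sigma$ lies on a special subvariety contained in the image of $\mathcal X$ in $M^r$. This subvariety is a component of $Z_\alpha$ for some $\alpha$ of moderate degree.*

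**Proof.** The parameter $\beta$ is at our disposal. At the index $n$, consider polynomials and matrices of degree at most $\ell^n$. Only finitely many such polynomials are defined over $\mathbb F_q$. The solutions of (2.1) are finite in number and non-degenerate, since the differential of (2.1) is multiplication by $\Phi_\psi$. Approximate solutions have order bounded below, as in (2.2).

So if $\beta$ grows fast enough, the field of definition is mild, the points are bounded and good, and a polynomial over $\mathbb F_q$ of moderate degree is negligible at $(\theta,y)$ only if it vanishes there.

Proposition 6.2 gives a moderate special-generic $\phi'\approx y$. It lies on $\mathcal X$, and $y$ lies on its locus. So $y$ lies on a $K$-conjugate of the special subvariety of which $\phi'$ is a generic point. Lemma 3.2(1) supplies $\alpha$. ∎

### 6.3 Deeply ramified orbits

It remains to treat the orbits excluded by Lemma 5.1.

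**Proposition 6.4.** *Suppose $\ell\to\infty$. Let $y$ be a bounded good CM point such that the conductor exponent $c$ of $H_O/L$ at $\mathfrak P$ is not moderate. Then every moderate $\phi'\approx y$ is special-generic.*

**Proof.** Here $v$ is finite, given by a prime element $\pi\in A$. Inside $L\otimes K_v$ we have $\mathfrak P^c\subset O_v$ and $\mathfrak P^{c-1}\not\subset O_v$. Choose $z\in\mathfrak P^{c-1}\smallsetminus O_v$ with $\pi z\in O_v$.

Let $j$ be such that $|A/\pi^j|$ is moderate, and put $z_j=z/\pi^{j-1}$. Then $z_j^2\in\mathfrak P^c$. So the units $1+bz_j$, for $b\in A/\pi^j$, are distinct modulo $O_v^\times$. They give $|A/\pi^j|$ distinct conjugates $\sigma y$ under the inertia group at $v$, each linked to $y$ by an isogeny of moderate size. Since $\sigma$ is an isometry, these conjugates are good, so no two are $\approx$ each other. Each is $\approx$ the point $\sigma\phi'$ of the locus $\mathcal X$ of $(\theta,\phi')$.

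Hensel's lemma matches the $\pi^{O(j)}$-torsion of $y$ with that of $\phi'$. So each $\sigma y$ is $\approx$ a quotient of $\phi'$ by a submodule of moderate size. This quotient is moderate, so it lies on $\mathcal X$ by Lemma 3.1(2). Diagonalising in $j$, we find that $\mathcal X$ contains non-moderately many distinct quotients of $\phi'$ by isogenies of degree at most $\ell$. They have the same transcendence degree as $\phi'$, so they are generic points of $\mathcal X$.

This last conclusion is purely algebraic. Re-embed the algebraic closure of $\mathbb F_q(u)$ in $\mathbb C_v$, over $K$, so that $u$ lands in $K_v$. Torsion fields are separable, so the inseparable degree is moderate and Corollary 6.3 applies. Thus a generic point of $\mathcal X$ lies on a special subvariety contained in the image of $\mathcal X$. It is therefore special-generic, and so is $\phi'$. ∎

## 7 Proof of the main results

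### 7.1 CM points on a subvariety

We first need Breuer's conjecture, without the separability hypothesis of [Hu].

**Proposition 7.1.** *A closed subvariety $X\subset M^r$ has only finitely many maximal special subvarieties.*

**Proof.** Suppose first that $X$ is defined over $K$. For a special subvariety $Y$ with field $L_Y$, let $\delta(Y)$ be the least degree of a generator $\alpha$ of $L_Y$ with $Y\subset Z_\alpha$. If the proposition fails, there are maximal special subvarieties $Y\subset X$ with $\delta=\delta(Y)\to\infty$.

We construct a CM point $x\in Y$ with $\delta\ll h(x)\ll\delta^2$, all of whose endomorphisms of degree less than $\delta$ lie in $L_Y$. If $Y$ is a point, take $x=Y$. Otherwise put $r'=1+\dim Y$. The genus of $L_Y$ and the degree of the conductor of $A[\alpha]$ are $\ll\delta$.

Choose a prime $\mathfrak Q$ of $L_Y$ of degree $\asymp\delta^2$. Choose $0\ne a\in\mathfrak Q$ and $b\in\mathfrak Q\smallsetminus\mathfrak Q^2$ of degree $\ll\delta^2$, such that the pole order of $b$ at $\infty$ is prime to $r'$ and more than twice that of $a$. A root $\omega$ of $T^{r'}+aT+b$ generates a separable extension $L/L_Y$, totally ramified at $\mathfrak Q$ and $\infty$.

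The lattice defining $Y$ contains a free $A[\alpha]$-module of index $q^{O(\delta)}$. Identifying this module with $A[\alpha,\omega]$ gives a CM point $x\in Y$ with $h(x)\asymp\delta^2$. If $\alpha'\in\operatorname{End}(x)$ has degree less than $\delta$, then $L_Y(\alpha')$ has genus $\ll\delta$. By Riemann–Hurwitz it is unramified at $\mathfrak Q$, so it equals $L_Y$.

Now put $\ell=\log h(x)$. By Lemma 2.1, the orbit of $x$ contains non-moderately many points linked by isogenies of moderate degree. Apply Corollary 6.3 and conjugate over $L$. We obtain a special subvariety $Y'\subset X$ through $x$, which is a component of $Z_{\alpha'}$ with $\deg\alpha'\le(\log\delta)^C<\delta$. Then $\alpha'\in L_Y$, so $Y\subset Y'$ by §2.1. Maximality gives $Y=Y'$, contradicting the definition of $\delta$.

Applying this case to unions of $K$-conjugates, we see that an irreducible subvariety with Zariski-dense CM points is special. CM points are dense in special subvarieties [Br, §4.4]. So for arbitrary $X$, the maximal special subvarieties are the components of the closure of its set of CM points. ∎

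### 7.2 CM points near a subvariety

**Proof of Theorem 2.3.** First let $M=M^r$. For each maximal special subvariety of $X$, fix a generator $\alpha_j$ of its field such that the subvariety is a component of $Z_{\alpha_j}$. We prove:

> $(*)$ There is $C$ such that, in any orbit whose order $O$ contains no $\alpha_j$, and for any $\ell\ge\log h$, the points with $\lambda_X(y)>\ell^CB(y)$ have density at most $q^{-\ell}$.

Suppose not, and take a sequence of counterexamples with $C\to\infty$. Let $\Sigma$ be the set of offending points. It suffices to find $\beta$ and a good point $y\in\Sigma$, with $\beta/2\le B(y)\le\beta$, which is $\approx$ a moderate special-generic module $\phi'$.

Indeed, the values $f_i(\phi')$ are then moderate and negligible, so $\phi'\in X$. Hence $\phi'$ lies in a special subvariety of $X$, and $\alpha_j\in\operatorname{End}(\phi')$ for some $j$. Goodness gives $\alpha_j\in O$, a contradiction.

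If $h$ is moderate, take any $y\in\Sigma$ and $\beta=B(y)$. Propositions 4.2(1) and 6.1 give what is needed.

Suppose $h$ is not moderate. Then $\ell\to\infty$. By Lemma 2.5, $B$ takes values in $\ll h\le q^\ell$ dyadic intervals. So we may assume that $\beta/2\le B\le\beta$ on $\Sigma$, with $\Sigma$ of density at least $q^{-3\ell}$. By Proposition 4.2(2), after halving the density, we may assume that all points of $\Sigma$ are good.

If the conductor exponent at $\mathfrak P$ is not moderate, apply Proposition 6.4. Otherwise apply Lemma 2.1 with a large moderate $n$. Since $\log|\operatorname{Pic}(O)|\asymp h$ is not moderate, we obtain at least $q^\ell$ distinct points $\mathfrak q*y\in\Sigma$. Lemma 5.1 and Proposition 6.2 apply to them. This proves $(*)$.

Now let $A$ and $\mathcal K$ be arbitrary, and use induction on $\dim X$. If $X$ is empty, then $\lambda_X\ll B$ by the Nullstellensatz.

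Choose a non-constant $\theta\in A$ and put $d=[K:\mathbb F_q(\theta)]$. Restriction to $\mathbb F_q[\theta]$ gives a finite morphism $\pi:M\to M^{rd}$ [Br, §3.2], which preserves endomorphism rings. We have
$$\lambda_{\pi(X)}(\pi y)\ge\lambda_X(y)-O(B(y)),\qquad B(\pi y)\ll B(y).$$
Apply $(*)$ to $\pi(X)$, with $\ell$ replaced by a constant multiple. Apart from a proportion $q^{-2\ell}$, every conjugate with $\lambda_X(y)>\ell^CB(y)$ lies on the fixed variety $\pi^{-1}(\bigcup_jZ_{\alpha_j})$. This variety has dimension at most $\dim X$.

Let $Y$ be the union of its components not contained in $X$. If such a conjugate $y$ is not on $X$, it is on $Y$. Then $\lambda_X(y)\ll\lambda_{X\cap Y}(y)+B(y)$ by the Nullstellensatz. Since $\dim(X\cap Y)<\dim X$, the induction hypothesis, applied with $2\ell$, completes the proof. ∎

**Proof of Theorem 2.2.** The point $x$ has fewer than $q^{Ch(x)}$ conjugates. Take $\ell=Ch(x)$ in Theorem 2.3. ∎

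### 7.3 Integral CM points

We first count the conjugates near the boundary by Hecke's unfolding, as in [ELMV]. For exact formulas for a related height, see [We]. Write $\mathcal L$ for any quantity of the form $(\log h)^C$, and assume $h$ is large.

**Lemma 7.2.** *Let $v=\infty$ and $b\ge1$. Consider an orbit.*

1. *The proportion of points with $B_r\ge b$ is at most $\mathcal L/b$.*
2. *For $a\geq2$, the proportion with $B_a\ge b$ is at most $\mathcal L\,b^{-(r-a+1)/(a-1)}$.*
3. *The mean of $B_r$ is at least $h/\mathcal L$.*

**Proof.** Let $\Gamma\subset L$ be any lattice with multiplier ring $O$. For $0\ne\omega\in\Gamma$ put $\kappa(\omega)=\mu_1\cdots\mu_r/|\omega|^r$. Let $n(b)$ be the mean, over the orbit of $\Gamma$, of the number of $\omega$ with $\kappa(\omega)\ge b$. We claim that
$$n(b)\le\mathcal L/b\quad\text{for all } b>0,\qquad n(b)\ge 1/(\mathcal Lb)\quad\text{for }1\le b\le q^{h/C}.\tag{7.1}$$

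We may assume $O_L\Gamma=O_L$. Let $Q$ be the size of the constant field of $L$, and put $I=[O_L:\Gamma]$ and $V=Q^{g(L)}I$. By Riemann–Roch, $\mu_1\cdots\mu_r\asymp V$. Since $I\le|\mathfrak c|\le I^r$, we have $\log V\asymp h$.

Let $\mathfrak S$ be the set of primes of $L$ above the $A$-support of $O_L/\Gamma$. The zeta function of $O_L$ with $\mathfrak S$ removed is
$$\frac1{1-QT}\exp\sum_{j\ge1}\epsilon_j\frac{(QT)^j}{j},\qquad\epsilon_j\ll\min(1,hQ^{-j/2}).$$
Here the first bound uses $[L:K]=r$, and the second is Weil's. On $|QT|\le1+1/\log h$ the sum is $O(\log\log h)$. By Cauchy's estimates, the number of ideals prime to $\mathfrak S$ of norm at most $N$ is at most $\mathcal LN$ for all $N$, and at least $N/\mathcal L$ for $N\gg V^{1/2}$. In the same way, the class number formula places $|\operatorname{Pic}(O_L)|/Q^{g(L)}$ between $1/\mathcal L$ and $\mathcal L$.

Averaging over idèle classes and unfolding gives
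$$n(b)\asymp\frac1{|\operatorname{Pic}(O_L)|}\int_{\Gamma_{\mathfrak S}}\#\Big\{\mathfrak a\text{ prime to }\mathfrak S:\ \mathrm N\mathfrak a\cdot \mathrm Ny\le\frac{\mu_1\cdots\mu_r}{b}\Big\}\,d^\times y.$$
Here $\mathrm Ny$ is the norm of the ideal generated by $y$, and the local units have volume one. The measure $d^\times y/\mathrm Ny$ is additive Haar measure times a factor between $1$ and $\mathcal L$, and $\Gamma_{\mathfrak S}$ has additive volume $1/I$. This proves the upper bound.

For each $\mathfrak P$, the lattice $\Gamma$ contains a $\mathfrak P$-unit. So the additive mean of $\log \mathrm Ny$ is $\ll\sum\deg\mathfrak p/|\mathfrak p|\ll\log h$, the sum being over the primes below $\mathfrak S$. Thus $\mathrm Ny\le V^{1/4}$ on at least half of $\Gamma_{\mathfrak S}$. This proves the lower bound for $b\le V^{1/4}$, and hence (7.1).

Taking $\Gamma=\Lambda$ gives (2), by Lemma 2.5 and
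$$\max\kappa\ge(\mu_a/\mu_1)^{r-a+1}\ge N_a^{(r-a+1)/(a-1)}.$$

Next take $\Gamma$ dual to $\Lambda$ under a non-zero $K$-linear form on $L$. Its successive minima are, up to scaling and bounded factors, the reciprocals of those of $\Lambda$. So $\max\kappa\asymp N_r\asymp B_r$, which gives (1).

The vectors with $\kappa>1$ lie in a sublattice of rank $r-1$, so the sum of their $\kappa$ is $\ll\max\kappa$. The mean of $B_r$ is therefore $\gg\sum_{j\ge1}q^jn(q^j)\ge h/\mathcal L$. This is (3). ∎

**Proof of Theorem 2.4.** Put $a=\lceil r/2\rceil$. For $a\le b<r$, the equation $f(g_1,\dots,g_b,0,\dots,0)=0$ defines a proper closed subvariety $X_b\subset M^b$. Let the $L_i$ be the conjugates of the fields of the maximal special subvarieties of the $X_b$. There are finitely many by Proposition 7.1, and $1<[L_i:K]<r$.

At a place $v$, scale each conjugate $y$ of $x$ so that $\min_i\operatorname{ord}g_i=0$, and put $\lambda(y)=\operatorname{ord}f(y)$. This is bounded below. We set $\lambda(y)=0$ if $f(y)=0$. We show that the mean of $\lambda$ is at most $\mathcal L$. For finite $v$ this follows by summing the tail estimate of Theorem 2.3.

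Let $v=\infty$. We first claim that
$$\lambda(y)\le h^CB_a(y).\tag{7.2}$$
Otherwise take counterexamples with $C\to\infty$, and put $\ell=h$ and $\beta=B_a(y)$. Let $b\ge a$ be the largest index with $g_b$ not negligible. If $b=r$, then $B(y)\le\beta\ell^C$, contradicting Theorem 2.2.

If $b<r$, rescale so that $g_b=1$, and choose a moderate approximation $\phi'$ of rank $b$. It lies on $X_b$, and it is special-generic by Proposition 6.1(1). So it lies on one of the maximal special subvarieties of $X_b$. By Proposition 6.1(2), the CM field contains some $L_i$. This contradiction proves (7.2).

Now fix a sufficiently large power $H$ of $h$, and then let $\ell$ be a sufficiently large multiple of $\log h$. Divide the conjugates into three classes.

- *Those with $B_a>H$.* There are none if $a=1$. Otherwise the exponent $(r-a+1)/(a-1)$ exceeds $1$. So (7.2) and Lemma 7.2(2) show that they contribute at most $1$ to the mean.
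- *Those with $B_a\le H$ and $\lambda>\ell^CB_r$.* By Theorem 2.3 and (7.2), they contribute at most $h^CHq^{-\ell}\le1$.
- *The rest.* Here $\lambda\le\ell^C\min(B_r,h^CH)$. By Lemma 7.2(1), they contribute at most $\mathcal L$.

So the mean of $\lambda$ is at most $\mathcal L$. The same holds for each of the finitely many conjugates of $f$.

Finally, $\operatorname{ord}j_f(y)=(q^r-1)\lambda(y)-k\operatorname{ord}g_r$ whenever $f(y)\neq0$. The term $\operatorname{ord}g_r$ vanishes at finite places. At $\infty$ it equals $B_r-1$, and its mean is $\operatorname{ht}(x)$. Average over the conjugates of the pair $(f,x)$ and apply the product formula. This gives
$$\deg_Sj_f(x)=k\operatorname{ht}(x)+O(\mathcal L).$$
Lemma 7.2(3) gives $\operatorname{ht}(x)\ge h/\mathcal L$. Hence $h$ is bounded when $j_f(x)$ is an $S$-unit, and there are only finitely many such $x$. ∎

**Remark 7.3.** The proofs do not compute the constants $C$. Theorems 2.2 and 2.3 have no restrictions, but Theorem 2.4 leaves three cases of question (C) open: inseparable CM fields, CM fields containing some $L_i$, and, for $r\ge4$, hypersurfaces whose closure contains the boundary stratum of rank $\lceil r/2\rceil$.

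## References

[An] G. Anderson, *$t$-motives*, Duke Math. J. 53 (1986).

[ABP] G. Anderson, W. D. Brownawell, M. Papanikolas, *Determination of the algebraic relations among special $\Gamma$-values in positive characteristic*, Ann. of Math. 160 (2004).

[AABP] B. Anglès, C. Armana, V. Bosser, F. Pazuki, *Drinfeld singular moduli, hyperbolas, units*, Adv. Math. 495 (2026).

[BPP] L. Baker, F. Pazuki, P. Pérez-Piña, *Drinfeld modules in rank 2 with CM and $S$-unit $j$-invariants*, arXiv:2606.05820.

[BIR] M. Baker, S. Ih, R. Rumely, *A finiteness property of torsion points*, Algebra Number Theory 2 (2008).

[BNS] G. Binyamini, D. Novikov, F. M. Saettone, *The Pila–Zannier strategy for Drinfeld modules and Drinfeld modular curves*, arXiv:2607.19952.

[Br] F. Breuer, *Special subvarieties of Drinfeld modular varieties*, J. Reine Angew. Math. 668 (2012); arXiv:math/0503452.

[BV] A. Buium, J. F. Voloch, *Integral points of abelian varieties over function fields of characteristic zero*, Math. Ann. 297 (1993).

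[DD] S. David, L. Denis, *Isogénie minimale entre modules de Drinfeld*, Math. Ann. 315 (1999).

[DF] L. Duan, J. Fang, *Galois representation of the product of two Drinfeld modules of generic characteristic*, arXiv:2603.27710.

[ELMV] M. Einsiedler, E. Lindenstrauss, P. Michel, A. Venkatesh, *Distribution of periodic torus orbits and Duke's theorem for cubic fields*, Ann. of Math. 173 (2011).

[Go] D. Goss, *Basic Structures of Function Field Arithmetic*, Springer, 1996.

[Ha1] P. Habegger, *The Tate–Voloch conjecture in a power of a modular curve*, Int. Math. Res. Not. (2014).

[Ha2] P. Habegger, *Singular moduli that are algebraic units*, Algebra Number Theory 9 (2015).

[Hay] D. Hayes, *Explicit class field theory in global function fields*, in: Studies in Algebra and Number Theory, Academic Press, 1979.

[HMR] S. Herrero, R. Menares, J. Rivera-Letelier, *There are at most finitely many singular moduli that are $S$-units*, Compos. Math. 160 (2024).

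[Hu] P. Hubschmid, *The André–Oort conjecture for Drinfeld modular varieties*, Compos. Math. 149 (2013).

[JMV] D. Jao, S. Miller, R. Venkatesan, *Expander graphs based on GRH with an application to elliptic curve cryptography*, J. Number Theory 129 (2009).

[NP] C. Namoijam, M. Papanikolas, *Hyperderivatives of periods and quasi-periods for Anderson $t$-modules*, Mem. Amer. Math. Soc. (2024).

[Ni] K. Nishioka, *Mahler Functions and Transcendence*, Lecture Notes in Math. 1631, Springer, 1996.

[PST] J. Pila, A. Shankar, J. Tsimerman, *Canonical heights on Shimura varieties and the André–Oort conjecture*, arXiv:2109.08788.

[Pi1] R. Pink, *The Mumford–Tate conjecture for Drinfeld-modules*, Publ. Res. Inst. Math. Sci. 33 (1997).

[Pi2] R. Pink, *Compact subgroups of linear algebraic groups*, J. Algebra 206 (1998).

[Qi] C. Qiu, *The Manin–Mumford conjecture and the Tate–Voloch conjecture for a product of Siegel moduli spaces*, Algebra Number Theory 17 (2023).

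[Ro] D. Rodriguez, *A lower bound for the distance between CM points on Shimura curves*, arXiv:2607.23270.

[Sc] T. Scanlon, *The conjecture of Tate and Voloch on $p$-adic proximity to torsion*, Int. Math. Res. Not. (1999).

[Ta] Y. Taguchi, *On $\varphi$-modules*, J. Number Theory 60 (1996).

[TV] J. Tate, J. F. Voloch, *Linear forms in $p$-adic roots of unity*, Int. Math. Res. Not. (1996).

[We] F.-T. Wei, *On Kronecker terms over global function fields*, Invent. Math. 220 (2020).
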